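\documentclass[a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{ssect}[subsection]{}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{remq}[subsection]{Remark}
\theoremstyle{plain}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{theo}[subsection]{Theorem}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Fpb}{\overline{\F}_p}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DM}{\mathrm{DM}_c}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Spec}{Spec}
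\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{On independence of $l$ for conductors over $\Q$\\
and for Betti numbers in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The conjecture of Serre--Tate and Fontaine, stated for arbitrary varieties
over a $p$-adic field, predicts that the Frobenius-semisimplified
Weil--Deligne representation on each $l$-adic cohomology group is independent
of $l\neq p$. Another classical conjecture predicts that the $l$-adic Betti
numbers of arbitrary varieties in characteristic $p$ are independent of~$l$.
We prove that the two conjectures are equivalent. Both follow from the
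independence of $l$ of the conductors at $p$ of smooth affine cubic
hypersurfaces over~$\Q$. The main step is unconditional. To any algebraic
cycle on a smooth projective variety over $\Fpb$, liftable or not, we attach
two smooth varieties over a number field whose inertia invariants detect, for
every $l$, whether the $l$-adic class of the cycle vanishes.
\end{abstract}

\section*{Introduction}

Let $p$ be a prime. Independence of $l\neq p$ is well understood for
alternating sums of cohomology groups. Gabber \cite{Gabber} over finite fields,
and Zheng \cite[1.16]{Zheng} over local fields, showed that compatibility of
local traces is preserved by the six operations. The second result extends work
of Ochiai \cite{Ochiai} and Vidal \cite{Vidal}. For an individual cohomology
group, two problems remain.

The first concerns a variety $X$ in characteristic $p$: is
$\dim H^i_c(X,\Q_l)$ independent of~$l$ \cite[p.~28]{Katz}? For $X$ proper and
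smooth this follows from Deligne's purity theorem. Van Dobben de Bruyn
\cite{vDdB} showed that the general case is equivalent to the independence of
$l$ of homological equivalence.

The second concerns a variety $X$ over a local field $K$ of residue
characteristic~$p$: is the Frobenius-semisimplified Weil--Deligne
representation on $H^i(X_{\bar K},\Q_l)$ independent of~$l$? The question goes
back to Serre and Tate \cite[Appendix]{ST} and to Fontaine \cite{Fontaine}; see
\cite[\S~3]{CL} for the formulation for arbitrary varieties. A positive answer
is what makes the conductor and the bad Euler factors of the cohomology of a
variety over $\Q$ well defined. For proper smooth $X$, it is known in dimension
$\le 2$ \cite{RZ,Saito} and in equal characteristic \cite{CL,LZ}.

We prove here that the two problems are equivalent. If $K$ has characteristic
$p$, the second problem contains the first, by extension of scalars. Over
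$\Q_p$ there is no such argument, because varieties and cycles need not lift,
and because Betti numbers in characteristic $0$ are independent of $l$ in any
case. We show nevertheless that the vanishing of any cycle class over $\Fpb$
can be read off from the rank of the monodromy operator of varieties over a
number field. Consequently, the independence of $l$ of conductors at $p$ for
smooth affine varieties over $\Q$ already implies both conjectures in full. We
do not prove either conjecture, and we do not treat $l=p$.

The results are stated in \S~\ref{s1}. In \S~\ref{s2} we replace an arbitrary
cycle by a power of the Chern class of a line bundle on a variety~$Y$. In
\S~\ref{s3} we blow up, in a product of projective spaces over a discrete
valuation ring, a copy of $Y\times\bP^m$ lying in the special fibre, and we take
a general affine complete intersection in the result. The line bundle extends
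to this scheme, and the exceptional divisor has an equation $t$, which is a unit
on the generic fibre. The cup product of $t$ with the power of the Chern class
has the given class as its residue, and Artin vanishing shows that it is zero
as soon as this residue is zero. The use of functions with vertical divisors to
make extensions with prescribed ramification is familiar from Mildenhall
\cite{Mildenhall} and Flach \cite{Flach}. The opposite implication, proved in
\S~\ref{s4}, is more formal. It combines the exterior power argument of
\cite{vDdB}, Bondarko's weight complexes, and Beilinson's description of
unipotent nearby cycles \cite{Beilinson}, whose motivic form is due to Ayoub
\cite{Ayoub}. Kahn \cite{Kahn} uses the same motivic functors to study
alternating products of Euler factors. In \S~\ref{s5} we give the analogous
equivalence for the semisimplicity of Frobenius.

\section{Independence of $l$ and inertia invariants}\label{s1}

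\begin{ssect}
The prime $p$ is fixed, and $l$ always denotes a prime $\neq p$. A
\emph{variety} over a field $F$ is a separated $F$-scheme of finite type. We
write
\[
H^i_l(X)=H^i(X_{\bar F},\Q_l),\qquad H^i_{c,l}(X)=H^i_c(X_{\bar F},\Q_l).
\]
For $X$ smooth and projective, $\cl_l$ denotes the $l$-adic cycle class map on
$\CH^*(X)_\Q$.

As in \cite{Zheng}, a \emph{local field} $K$ is the fraction field of an
excellent henselian discrete valuation ring with finite residue field. The
residue characteristic is always~$p$. Let $I_K\subset W_K\subset G_K$ be the
inertia group, the Weil group and the Galois group. The \emph{degree} of
$\sigma\in W_K$ is the integer $s$ such that $\sigma$ induces $\Fr^s$ on the
residue field, $\Fr$ being the geometric Frobenius. An $l$-adic representation
$A$ of $G_K$ has a nilpotent monodromy operator $N:A\to A(-1)$.
\end{ssect}

\begin{defn}
A family $(A_l)_{l\neq p}$ of $l$-adic representations of $G_K$ is
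\emph{strictly compatible} if, for all $\sigma\in W_K$ and $j\ge 0$, the trace
$\Tr(\sigma,A_l/\Ker N^j)$ is a rational number independent of~$l$.
\end{defn}

This amounts to the compatibility of the Frobenius-semisimplified Weil--Deligne
representations, in the sense of \cite[8.8, 8.9]{Deligne}. The condition for
$j=0$ alone is the $\Q$-compatibility of \cite[1.14]{Zheng}. The group $I_K$ acts
on $\Ker N$ through a finite quotient, and $A_l^{I_K}=(\Ker N)^{I_K}$. So in a
strictly compatible family the dimension of $A_l^{I_K}$, the Euler factor and
the Artin conductor are independent of~$l$.

Our main result is the following.

\begin{theo}\label{th.main}
The following conditions on $p$ are equivalent.
\begin{itemize}
\item[\textup{(A)}] For every variety $X$ over a field of characteristic $p$ and
every $i$, the dimension of $H^i_{c,l}(X)$ is independent of~$l$.
\item[\textup{(A$'$)}] For every smooth projective variety over $\Fpb$, the
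kernel of $\cl_l$ is independent of~$l$.
\item[\textup{(B)}] For every local field $K$, every variety $X$ over $K$ and
every $i$, the families $(H^i_l(X))_l$ and $(H^i_{c,l}(X))_l$ are strictly
compatible.
\item[\textup{(B$'$)}] The same statement holds for $K=\Q_p$.
\item[\textup{(C)}] For every smooth affine hypersurface $T$ of degree $\le 3$
over $\Q$ and every $i$, the exponent of $p$ in the conductor of $H^i_l(T)$ is
independent of~$l$.
\item[\textup{(C$'$)}] For every such $T$ and $i$, the dimension of the
invariants of the inertia group at $p$ in $H^i_l(T)$ is independent of~$l$.
\end{itemize}
\end{theo}

The equivalence of (A) and (A$'$) is \cite[Th.~1]{vDdB}, where it is also shown
that it suffices to check (A) over $\Fpb$. The passage from characteristic $0$
to characteristic $p$ rests on the following unconditional statement.

\begin{theo}\label{th.key}
Let $Z$ be a connected smooth projective variety over $\Fpb$ and let
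$z\in\CH^c(Z)_\Q$, $c\ge 1$. There exist a number field $F$ in which $p$ is
inert, a smooth affine $F$-variety $U$ of pure dimension $n$, and an open subset
$V\subset U$ with smooth complement, having the following property. For every
$l\neq p$, the inertia group $I$ at $p$ acts unipotently on $H^n_l(U)$ and on
$H^n_l(V)$, and
\[
\dim H^n_l(U)^I-\dim H^n_l(V)^I=
\begin{cases}
0&\text{if }\cl_l(z)=0,\\
1&\text{if }\cl_l(z)\neq 0.
\end{cases}
\]
\end{theo}

We prove \ref{th.key} in \ref{ss.key} and finish the proof of \ref{th.main} in
\ref{ss.end}.

\begin{remq}
(i) Condition (C) involves no Frobenius element. By \ref{th.main} it implies the
independence of $l$ of all Weil group traces on each cohomology group, in
particular for proper smooth varieties.

(ii) Condition (B) for $K=\F_p((t))$ implies (A), by extension of scalars. So
the conjectures over $\Q_p$ and over $\F_p((t))$ are equivalent.

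(iii) The proof that (C) or (C$'$) implies (A$'$) works for any fixed pair of
primes. One may also use projective, possibly singular, varieties in (C$'$)
(see \ref{rq.proj}). Our argument does not deduce (A) from the case of proper
smooth varieties in (B).
\end{remq}

\section{Algebraic cycles and reduction to the case of a line bundle}\label{s2}

In this section the base field is algebraically closed. Cohomology has
coefficients in $\Q_l$, and Tate twists are omitted.

\begin{lemm}\label{l.line}
Let $Z$ and $z$ be as in \ref{th.key}. There exist a connected smooth projective
variety $Y$ over $\Fpb$, a line bundle $\xi$ on $Y$ and an integer $r\ge 2$ such
that, for every $l$,
\[
\cl_l(z)=0\iff c_1(\xi)^r=0\text{ in }H^{2r}(Y,\Q_l).
\]
\end{lemm}

\begin{proof}
The Chern character $K_0(Z)_\Q\to\CH^*(Z)_\Q$ is bijective
\cite[15.2.16]{Fulton}. After replacing $z$ by a nonzero multiple, we can write
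$z=\ch(A)-\ch(B)$, with $A$ and $B$ vector bundles of the same rank. Choose a
line bundle $M$ and a surjection $\cO_Z^{\,r}\to B\otimes M$ with $r\ge2$. Let
$B'$ be its kernel. The vector bundle $\cE=(A\otimes M)\oplus B'$ has rank $r$,
and
\[
\ch(\cE)=r+z\cdot\ch(M).
\]
As $\ch(M)$ is invertible, Newton's identities show that $\cl_l(z)=0$ if and
only if the $l$-adic Chern classes $c_1(\cE),\dots,c_r(\cE)$ all vanish. Take
$Y=\bP(\cE)$ and $\xi=\cO(1)$. Then $H^*(Y)$ is free over $H^*(Z)$ with basis
$1,c_1(\xi),\dots,c_1(\xi)^{r-1}$, and
$c_1(\xi)^r=\sum_{i=1}^r\pm c_i(\cE)\,c_1(\xi)^{r-i}$.
\end{proof}

We shall use the following standard form of the weak Lefschetz theorem.

\begin{lemm}\label{l.lef}
Let $\overline W$ be smooth and projective of pure dimension $e$. Let $B+H$ be a
divisor with strict normal crossings on $\overline W$, with $H$ smooth and
ample. Put $W=\overline W-B$.

\textup{(i)} The map $H^i(W)\to H^i(W\cap H)$ is bijective for $i<e-1$ and
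injective for $i=e-1$.

\textup{(ii)} For $i\le e$, the kernel of $H^i(W)\to H^i(W-H)$ is
$[H]\cdot H^{i-2}(W)$.
\end{lemm}

\begin{proof}
The inclusion $u:W\to\overline W$ is affine, so $Ru_*\Q_l[e]$ is perverse. Since
$\overline W-H$ is affine, $H^i_c(\overline W-H,Ru_*\Q_l)=0$ for $i<e$
\cite[4.1.2, 4.1.3]{BBD}. By transversality, $(Ru_*\Q_l)|H$ is the derived
direct image of $\Q_l$ from $W\cap H$. This gives (i). The kernel in (ii) is the
image of the Gysin map $H^{i-2}(W\cap H)\to H^i(W)$. By (i), every class in
$H^{i-2}(W\cap H)$ comes from $W$, and (ii) follows from the projection formula.
\end{proof}

\section{Semistable degenerations and proof of \ref{th.key}}\label{s3}

\begin{ssect}
By lifting irreducible polynomials modulo $p$, choose number fields
$F_1\subset F_2\subset\cdots$ with $[F_a:\Q]=a!$, in each of which $p$ is inert.
The union $R_0$ of their local rings at $p$ is a discrete valuation ring with
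uniformizer $p$ and residue field $k=\Fpb$. Let $R$ be its henselization and let
$L\subset\overline\Q$ be the fraction field of~$R$. Then
$I=\Gal(\overline\Q/L)$ is an inertia group at $p$, for $\Q$ and for each~$F_a$.

All the equations below will be chosen with coefficients in $R_0$ or in its
fraction field, so that the construction descends to some~$F_a$. None of the
choices depends on~$l$. We work after base change to~$R$. For a scheme $W$ of
finite type over $R$, we write $H^i(W)=H^i(W,\Q_l)$, \emph{without extension of
scalars}. These spaces have finite dimension \cite[Th.\ finitude]{SGA4d}. We
omit Tate twists, which are trivial over~$R$. The Kummer class of a unit $t$ on
$W$ is denoted by $(t)\in H^1(W)$.
\end{ssect}

\begin{ssect}\label{ss.constr}
Let $Y$ be a connected smooth projective variety over $k$ and let $n\ge1$. Fix a
closed immersion $Y\hookrightarrow\bP^m_k\times\bP^m_k$ with $m>n+\dim Y$. Put
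\[
Y_0=\bP^m_k\times\bP^m_k,\qquad Y_1=Y,\qquad
P=\bP^m_R\times\bP^m_R\times\bP^m_R .
\]
Let $h_1,h_2,h_3$ be the three hyperplane classes on $P$. Put
$\cO(1)=\cO(1,1,1)$, with class $h=h_1+h_2+h_3$.

Let $\widetilde P$ be the blow-up of $P$ along the smooth subvariety
$Y\times\bP^m_k$ of the special fibre $P_k$. In suitable \'etale coordinates the
centre is given by $p=y_1=\dots=y_b=0$. One chart of the blow-up, with
coordinates $y_i/p$, is smooth over $R$. In the other charts $p=y_i\cdot(p/y_i)$
is a product of two coordinates. So $\widetilde P$ is regular and strictly
semistable. Its special fibre is $E_0+E_1$, where $E_0$ is the strict transform
of $P_k$ and $E_1$ is the exceptional divisor. Put $E_j^\circ=E_j-E_{1-j}$. Then
$E_0^\circ=P_k-Y\times\bP^m_k$, and $E_1^\circ$ is a bundle of affine spaces
over $Y\times\bP^m_k$. The projection to the first two factors of $P$ maps $E_j$
to~$Y_j$.

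Choose $d>0$ such that $\cO(d)(-E_1)$ is very ample on $\widetilde P$. Then so is
$\cO(d+1)(-E_1)$. We choose successively hyperplane sections
\[
D_0\in|\cO(d+1)(-E_1)|,\qquad D_1,H_1,\dots,H_{3m-n}\in|\cO(d)(-E_1)|.
\]
Each is required to be transversal to $E_0$, $E_1$ and $E_0\cap E_1$, and to the
intersections of these with any set of the divisors already chosen. This is
possible by Bertini's theorem over $k$; the equations are then lifted to~$R_0$.
The sum of all these divisors and of $E_0+E_1$ has strict normal crossings on
$\widetilde P$. Put
\[
X=H_1\cap\dots\cap H_{3m-n},\qquad \cU=X-(D_0\cup D_1),\qquad U=\cU_L,
\]
\[
U_j=\cU\cap E_j,\qquad U_j^\circ=\cU\cap E_j^\circ\qquad(j=0,1).
\]
The scheme $\cU$ is regular and affine, of relative dimension $n$ over~$R$.

Let $s_0$ be the section of $\cO(d+1)$ on $\widetilde P$ with divisor $D_0+E_1$,
and $s_1$ the section of $\cO(d)$ with divisor $D_1+E_1$. Then $s_0/s_1$
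trivializes $\cO(1)$ on~$\cU$. The rational function $t_1=s_1^{d+1}/s_0^{\,d}$
has divisor
\begin{equation}\label{eq.div}
E_1+(d+1)D_1-dD_0 .
\end{equation}
Put $t_0=p/t_1$. On $\cU$, the function $t_j$ has divisor $U_j$ for $j=0,1$.
\end{ssect}

\begin{lemm}\label{l.two}
\textup{(i)} We have $H^i(\cU)=0$ for $i>n$.

\textup{(ii)} The pull-back $H^n(Y_j)\to H^n(U_j^\circ)$ is injective for
$j=0,1$.
\end{lemm}

\begin{proof}
(i) Let $u:\cU\to X$ be the inclusion. Near any closed point, $X$ is smooth over
$S=\Spec R$ or over $S=\Spec R[x,y]/(xy-p)$, and $D_0+D_1$ cuts out a divisor
with normal crossings relative to~$S$. So the formation of $Ru_*\Q_l$ commutes
with base change on $S$ \cite[Th.\ finitude, App., 1.3.3]{SGA4d}, and in
particular with restriction to the special fibre. Proper base change for $X$
then gives $H^i(\cU)=H^i(\cU_k)$. This group vanishes for $i>n$ by Artin's
theorem, since $\cU_k$ is affine of dimension~$n$.

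(ii) In degrees $\le n$ we have
\[
H^*(E_j^\circ)=H^*(Y_j\times\bP^m_k)=H^*(Y_j)[h_3].
\]
For $j=1$ the first equality is homotopy invariance. For $j=0$ it holds because
$Y\times\bP^m_k$ has codimension $>n$ in~$P_k$. The class $h-h_3$ comes from
$Y_j$, so the map
\[
H^n(Y_j)\to H^n(E_j^\circ)/hH^{n-2}(E_j^\circ)
\]
is bijective. It remains to show that the kernel of
$H^n(E_j^\circ)\to H^n(U_j^\circ)$ is $hH^{n-2}(E_j^\circ)$.

The bundle $\cO(E_1)\simeq\cO(-E_0)$ is trivial on $E_j^\circ$. So on
$E_j^\circ$ we have $[D_0]=(d+1)h$ and $[D_1]=dh$. We apply \ref{l.lef},
starting from $\overline W=E_j$, of dimension $3m$, and $B=E_0\cap E_1$. By
\ref{l.lef}~(ii), the kernel of $H^n(E_j^\circ)\to H^n(E_j^\circ-D_0)$ is
$hH^{n-2}(E_j^\circ)$. On $E_j^\circ-D_0$ we have $h=0$, hence $[D_1]=0$. By
\ref{l.lef}~(ii) again, removing $D_1$ is injective on~$H^n$. Finally, by
\ref{l.lef}~(i), each of the successive restrictions to $H_1,\dots,H_{3m-n}$ is
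injective on $H^n$, since the dimension never drops below~$n$.
\end{proof}

\begin{prop}\label{p.res}
Let $\zeta\in H^n(\bP^m_R\times\bP^m_R)=H^n(Y_0)$ be nonzero. The two classes
\[
x_j=\zeta\cup(t_j)\in H^{n+1}(U),\qquad j=0,1,
\]
span a space of dimension $1$ if $\zeta|Y=0$, and of dimension $2$ if
$\zeta|Y\neq0$.
\end{prop}

\begin{proof}
The same formula defines a class $\tilde x_j\in H^{n+1}(\cU-U_j)$ which
extends~$x_j$. Absolute purity \cite{purity} for the regular divisor $U_j$ of
$\cU$ gives an exact sequence
\begin{equation}\label{eq.gysin}
H^{n+1}(\cU)\to H^{n+1}(\cU-U_j)\to H^n(U_j)\to H^{n+2}(\cU).
\end{equation}
The middle arrow sends $\tilde x_j$ to $\pm\zeta|U_j$, because $t_j$ is an
equation of~$U_j$. By \ref{l.two}~(i) this arrow is bijective. If $\zeta|Y=0$,
then $\zeta|U_1=0$, so $\tilde x_1=0$ and $x_1=0$.

Now consider the divisor $U_j^\circ$ of $\cU-U_{1-j}$, whose complement is~$U$.
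It gives a residue map $\partial_j:H^{n+1}(U)\to H^n(U_j^\circ)$. We have
$\partial_jx_j=\pm\zeta|U_j^\circ$, and $\partial_jx_{1-j}=0$ since $x_{1-j}$
extends to $\cU-U_{1-j}$. By \ref{l.two}~(ii), $\partial_0x_0\neq0$ in all
cases, and $\partial_1x_1\neq0$ if $\zeta|Y\neq0$. The proposition follows.
\end{proof}

\begin{ssect}\label{ss.key}
\begin{proof}[Proof of \ref{th.key}]
Take $Y$, $\xi$, $r$ as in \ref{l.line} and put $n=2r$. Write $\xi$ as a quotient
of two very ample line bundles. This gives, for $m$ as large as we wish, a
closed immersion $Y\hookrightarrow\bP^m_k\times\bP^m_k$ with
$\cO(1,-1)|Y\simeq\xi$. We apply \ref{ss.constr} and put $\zeta=(h_1-h_2)^r$.
Then $\zeta\neq0$, and $\zeta|Y=0$ if and only if $\cl_l(z)=0$.

(a) \emph{Definition of $V$.} By Bertini's theorem over the fraction field of
$R_0$, choose $r$ members of the very ample system $|\cO(3,1,2)|$ which, together
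with $D_0$ and $D_1$, cut out a divisor with strict normal crossings on~$X_L$.
Let $\overline\Gamma\subset X_L$ be their intersection. Put
\[
\Gamma=\overline\Gamma\cap U,\qquad V=U-\Gamma .
\]
Since $\cO(3,1,2)=\cO(1,-1,0)\otimes\cO(2)$ and $\cO(1)$ is trivial on $U$, the
class of $\Gamma$ in $H^n(U)$ is~$\zeta$.

(b) \emph{The group $H^1(\Gamma)$.} The variety $\overline\Gamma$ has dimension
$r\ge2$ and is obtained from $P_L$ by taking smooth ample divisors successively.
By the weak Lefschetz theorem, $H^1_l(\overline\Gamma)=0$, and
$\overline\Gamma$, $\overline\Gamma\cap D_0$ and $\overline\Gamma\cap D_1$ are
geometrically connected. So the residues along $D_0$ and $D_1$ identify
$H^1_l(\Gamma)$ with the kernel of the cycle class map
$\Q_l^2\to H^2_l(\overline\Gamma)$. This map is nonzero, since the divisors are
ample. By \eqref{eq.div}, $H^1_l(\Gamma)$ is therefore the line spanned
by~$(t_1)$. The group $H^1(I,\Q_l)$ is the line spanned by $(p)=(t_0)+(t_1)$. The
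Hochschild--Serre sequence now shows that $(t_0),(t_1)$ is a basis of
$H^1(\Gamma)$.

By the projection formula, the Gysin map $\gamma:H^1(\Gamma)\to H^{n+1}(U)$ sends
$(t_j)$ to~$x_j$. By \ref{p.res}, its rank is $1$ if $\cl_l(z)=0$ and $2$
otherwise.

(c) \emph{Counting invariants.} For an $l$-adic representation $A$ of $I$, the
spaces $H^0(I,A)$ and $H^1(I,A)$ have the same dimension, and the higher
cohomology vanishes. For a variety $W$ over $L$, put
$\nu^i(W)=\dim H^i_l(W)^I$. The Hochschild--Serre sequence gives
$\dim H^i(W)=\nu^i(W)+\nu^{i-1}(W)$, whence
\[
\nu^n(W)=\sum_{i\le n}(-1)^{n-i}\dim H^i(W).
\]
As $\Gamma$ is smooth of codimension $r=n/2$ in $U$, we have $H^i(U)=H^i(V)$ for
$i<n-1$, and an exact sequence
\begin{multline*}
0\to H^{n-1}(U)\to H^{n-1}(V)\to H^0(\Gamma)\to H^n(U)\\
\to H^n(V)\to H^1(\Gamma)\to\Img\gamma\to0 .
\end{multline*}
Here $\dim H^0(\Gamma)=1$ and $\dim H^1(\Gamma)=2$. Taking the alternating sum
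of dimensions, we get
\[
\nu^n(U)-\nu^n(V)=\rk\gamma-1 .
\]
By (b), this is the formula of the theorem.

(d) \emph{Unipotence.} The schemes $X$, $X\cap D_0$, $X\cap D_1$ and
$X\cap D_0\cap D_1$ are proper and strictly semistable over~$R$. So $I$ acts
unipotently on the cohomology of their geometric generic fibres \cite{RZ}, and
hence on $H^*_l(U)$. It acts trivially on $H^1_l(\Gamma)$. The exact sequence
$H^n_l(U)\to H^n_l(V)\to H^1_l(\Gamma)$ shows that it acts unipotently on
$H^n_l(V)$.

It remains to take for $F$ a field $F_a$ over which $U$ and $\Gamma$ are defined.
\end{proof}
\end{ssect}

The next lemma is a classical reduction to hypersurfaces.

\begin{lemm}\label{l.cubic}
Let $W$ be a smooth quasi-projective variety of pure dimension over a number
field~$F$. There exist a smooth affine hypersurface $T$ of degree $\le3$ over
$\Q$ and an integer $c\ge1$ such that, for all $l$ and all $i\ge0$,
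\[
H^{i+2c-1}_l(T)\simeq\mathrm{Ind}_{G_F}^{G_\Q}H^i_l(W)(-c).
\]
\end{lemm}

\begin{proof}
Regarding $W$ as a $\Q$-scheme replaces its cohomology by the induced
representation, so we may assume $F=\Q$. By Jouanolou's lemma
\cite[1.5]{Jouanolou}, there is an affine variety $W'$ which is a bundle of
affine spaces over~$W$. After introducing new variables for monomials, we can
embed $W'$ in some $\bA^a$, with codimension $c\ge1$, as the zero scheme of
polynomials $f_1,\dots,f_s$ of degree $\le2$. The hypersurface
$T\subset\bA^{a+s}$ defined by $\sum_j y_jf_j(x)=1$ is smooth, and is a bundle of
affine spaces over $\bA^a-W'$. The Gysin sequence gives
$H^{i+2c-1}_l(\bA^a-W')\simeq H^i_l(W')(-c)$.
\end{proof}

\begin{ssect}\label{ss.CA}
\begin{proof}[Proof that \textup{(C)} or \textup{(C$'$)} implies \textup{(A$'$)}]
It suffices to consider a cycle $z$ as in \ref{th.key}. Apply \ref{l.cubic} to
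$W=U$ and to $W=V$, with $i=n$. As $p$ is inert in $F$, the restriction of
$H^{n+2c-1}_l(T)$ to $I$ is a sum of $[F:\Q]$ conjugates of $H^n_l(W)|I$ under the
decomposition group. So it is unipotent, and its space of invariants has
dimension $[F:\Q]\dim H^n_l(W)^I$. Its conductor exponent is the codimension of
this space. Its dimension is independent of $l$, by comparison with singular
cohomology. Under either hypothesis, $\dim H^n_l(U)^I$ and $\dim H^n_l(V)^I$ are
thus independent of~$l$. By \ref{th.key}, so is the vanishing of $\cl_l(z)$.
\end{proof}
\end{ssect}

\begin{remq}\label{rq.proj}
Let $\overline W$ be the descent of $X_L$ to $F$, and let $W=U$ or~$V$. Gluing two
copies of $\overline W$ along $\overline W-W$ gives a projective variety with
cohomology $H^*_l(\overline W)\oplus H^*_{c,l}(W)$. By Poincar\'e duality,
$\dim H^n_{c,l}(W)^I=\dim H^n_l(W)^I$. So (A$'$) also follows from the analogue
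of (C$'$) for projective varieties over~$\Q$.
\end{remq}

\section{Independence of $l$ of monodromy and end of the proof of
\ref{th.main}}\label{s4}

\begin{ssect}\label{ss.mot}
For $S$ excellent of finite dimension, let $\DM(S)$ be the category of
constructible motives over $S$ with rational coefficients. It is an idempotent
complete tensor triangulated category. These categories are stable under the
six operations. For $l$ invertible on $S$, there are symmetric monoidal
realization functors $\rho_l:\DM(S)\to D^b_c(S,\Q_l)$ which commute with the six
operations (\cite[\S~7.2]{CD}; see also \cite{Ayoub}). When $S$ is the spectrum
of a field, we write $H^i_l(M)$ for the Galois representation
$\mathcal H^i(\rho_lM)$. For a variety $a:X\to S$ we put $h(X)=a_*\one$. Then
$H^i_l(h(X))=H^i_l(X)$ and $H^i_l(a_!\one)=H^i_{c,l}(X)$.

Let $\kappa$ be a finite field of characteristic~$p$. The direct summands of the
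objects $h(X)(c)[2c]$, for $X$ smooth and projective over $\kappa$, form the
category of Chow motives. On this category $H^*_l$ is the usual $l$-adic
cohomology. A morphism $g$ of Chow motives is given by a cycle on a product, and
$H^*_l(g)=0$ if and only if the $l$-adic class of this cycle is zero. Every Chow
motive $Q$ has an endomorphism $\phi$, obtained from the Frobenius morphism,
which induces $\Fr$ for all~$l$. The projector of $H^*_l(Q)$ onto $H^b_l(Q)$ is a
polynomial in $\phi$ with rational coefficients independent of~$l$
\cite[Th.~2]{KM}.

By \cite{Bondarko2}, Chow motives form the heart of a bounded weight structure
on $\DM(\kappa)$. So for $M\in\DM(\kappa)$ there is a bounded complex $Q^\bullet$
of Chow motives and, for each $l$, a $\Fr$-equivariant spectral sequence
\begin{equation}\label{eq.wss}
E_1^{ab}=H^b_l(Q^a)\Rightarrow H^{a+b}_l(M),
\end{equation}
in which $d_1$ is induced by the differential of $Q^\bullet$
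\cite[\S~2.3]{Bondarko1}. It degenerates at $E_2$, because $E_1^{ab}$ is pure of
weight~$b$.
\end{ssect}

\begin{lemm}\label{l.fin}
Assume \textup{(A$'$)}. Let $g:M\to M'$ be a morphism in $\DM(\kappa)$. For every
$i$, the trace of $\Fr$ on $\Img H^i_l(g)$ is rational and independent of~$l$.
\end{lemm}

\begin{proof}
(a) \emph{The case of Chow motives.} Composing $g$ with a polynomial in $\phi$, we
may assume that $H^b_l(g)=0$ for $b\neq i$ and all~$l$. Put
$A_l=\Img H^i_l(g)$. For $s\ge1$, let $g_s$ be the composite of $g^{\otimes s}$
with the antisymmetrizer if $i$ is even, and with the symmetrizer if $i$ is odd.
The image of $H^*_l(g_s)$ is $\bigwedge^sA_l$. By (A$'$), its vanishing is
independent of~$l$. So $s=\dim A_l$ is independent of $l$, as in \cite{vDdB}. We
may assume $s>0$.

The endomorphism $\Phi=\sum 1\otimes\dots\otimes\phi\otimes\dots\otimes1$ of
$M'^{\otimes s}$ acts on the line $\bigwedge^sA_l$ by the algebraic number
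$\tau_l=\Tr(\Fr,A_l)\in\Q_l$. For a polynomial $\mu$ with rational coefficients,
$\mu(\tau_l)=0$ if and only if $H^*_l(\mu(\Phi)\circ g_s)=0$. By (A$'$), the
$\tau_l$ all have the same minimal polynomial over~$\Q$. This irreducible
polynomial has a root in $\Q_l$ for every $l\neq p$. By Chebotarev's theorem it
has degree~$1$.

(b) \emph{The case $g=\mathrm{id}_M$.} By \eqref{eq.wss}, the class of $H^i_l(M)$
in the Grothendieck group is
\[
\sum_{a+b=i}\bigl([E_1^{ab}]-[\Img d_1^{a,b}]-[\Img d_1^{a-1,b}]\bigr),
\]
and (a) applies to each term.

(c) \emph{The general case.} Let $C$ be a cone of $g$. Use (b) and induction on
$i$ in the exact sequences
\[
0\to\Img H^i_l(g)\to H^i_l(M')\to H^i_l(C)\to H^{i+1}_l(M)
\to\Img H^{i+1}_l(g)\to0 .\qedhere
\]
\end{proof}

\begin{theo}\label{th.mot}
Assume \textup{(A$'$)}. Let $K$ be a local field and let $f:M\to M'$ be a morphism
in $\DM(K)$. For every $i$, the family $(\Img H^i_l(f))_l$ is strictly
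compatible.
\end{theo}

\begin{proof}
Put $B_l=\Img H^i_l(f)$ and fix $j\ge0$. We must show that the traces of
$\sigma\in W_K$ on $B_l/\Ker N^j$ are rational and independent of~$l$. It
suffices to let $l$ range over two primes. By \cite[1.15]{Zheng}, it suffices to
treat $\sigma$ of positive degree.

Choose an open subgroup $I'\subset I_K$, normal in $G_K$, which acts unipotently
on $H^*_l(M)$ and $H^*_l(M')$ for both primes. The closed subgroup of $G_K$
generated by $I'$ and $\sigma$ is open, and its intersection with $I_K$ is~$I'$.
We replace $K$ by the corresponding finite extension. Then $\sigma$ has degree
$1$ and $I=I_K$ acts unipotently. Choose $e\ge1$ such that $N^e=0$ on all these
cohomology groups. Let $\kappa=\F_q$ be the residue field and $\pi$ a uniformizer.

Let $\cK\in\DM(K)$ be the Kummer motive of $\pi$, that is, the cone of
$h(\Gm)\to h(\{1,\pi\})$. It fits into a triangle
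$\one\to\cK\to\one(-1)\to{}$. Its realization is concentrated in degree $0$ and
has nonzero monodromy. Put $\Lambda_m=\Sym^m\cK$. The two arrows of the triangle
induce morphisms
\[
u:\Lambda_m\to\Lambda_{m+1},\qquad v:\Lambda_m\to\Lambda_{m-1}(-1).
\]
Let $x\in\rho_l\cK$ be an eigenvector of $\sigma$ for the eigenvalue~$q$. Then
$\rho_l\Lambda_m$ is the space of polynomials of degree $\le m$ in $x$, and $u$ is
realized by the inclusion. After choosing a basis of $\Q_l(1)$ and scaling $x$,
the monodromy is $\partial=d/dx$, and $v$ is realized by a nonzero multiple
of~$\partial$.

Let $A$ be a representation of $G_K$ with unipotent inertia and $N^e=0$. The
cohomology of $I$ with coefficients in $A\otimes\rho_l\Lambda_m$ is given by the
kernel and the cokernel of $\nabla=N+\partial$. On $A[x]$ we have
$\nabla=\exp(-xN)\circ\partial\circ\exp(xN)$. This has two consequences.

($\alpha$) For $m\ge e$, evaluation at $x=0$ is a $\sigma$-equivariant isomorphism
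$\Ker\nabla\to A$, with inverse $a\mapsto\exp(-xN)a$. It turns $u$ into the
identity and $\partial$ into~$-N$.

($\beta$) The map $u^e$ induces zero on $\Coker\nabla$. Indeed, a polynomial $y$ of
degree $\le m$ is the image under $\nabla$ of
$\int_0^x\exp((w-x)N)\,y(w)\,dw$, which has degree $\le m+e$.

Let $\chi:\DM(K)\to\DM(\kappa)$ be the direct image from the generic point to
$\Spec\cO_K$, followed by restriction to the closed point. Then
$H^i_l(\chi(-))=H^i(I,\rho_l(-))$, and $\Fr$ acts on this group as $\sigma$ does.
For $m\ge e$, the Hochschild--Serre sequence and ($\alpha$) give a
$\sigma$-equivariant exact sequence
\begin{equation}\label{eq.HS}
0\to H^1(I,H^{i-1}_l(M)\otimes\rho_l\Lambda_m)\to
H^i_l(\chi(M\otimes\Lambda_m))\to H^i_l(M)\to0 .
\end{equation}
By ($\beta$), the map induced by $u^e$ on the middle term factors through the
quotient $H^i_l(M)$. By ($\alpha$), it is injective on this quotient. The same
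holds with $M'(-j)$ in place of~$M$.

Take $m\ge e+j$, and consider the morphism
\[
g=\chi(f\otimes u^ev^j):\chi(M\otimes\Lambda_m)\to
\chi(M'\otimes\Lambda_{m-j+e}(-j))
\]
of $\DM(\kappa)$. By the above, $H^i_l(g)$ is the composite of a surjection onto
$H^i_l(M)$, a nonzero multiple of $N^j\circ H^i_l(f)$, and an injection. So its
image, with the action of $\Fr$, is isomorphic to $B_l/\Ker N^j$ with the action
of~$\sigma$. We conclude by \ref{l.fin}.
\end{proof}

\begin{ssect}\label{ss.end}
\begin{proof}[End of the proof of \ref{th.main}]
Conditions (A) and (A$'$) are equivalent by \cite[Th.~1]{vDdB}. To see that
(A$'$) implies (B), apply \ref{th.mot} to the identity of $a_*\one$ and of
$a_!\one$, where $a:X\to\Spec K$. Clearly (B) implies (B$'$), and (B$'$) implies
both (C) and (C$'$). Each of the last two conditions implies (A$'$) by
\ref{ss.CA}.
\end{proof}
\end{ssect}

\begin{remq}
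Suppose that the conditions of \ref{th.main} hold. Let $X$ be a scheme of finite
type over $\cO_K$ and let $M\in\DM(X)$. Apply \ref{l.fin} and \ref{th.mot} at the
closed points of the two fibres. We find that each system of cohomology sheaves
$(\mathcal H^i(\rho_lM))_l$ is $\Q$-compatible in the sense of
\cite[4.13]{Zheng}. So for complexes obtained from constant sheaves by the six
operations, (C) implies that the conclusion of \cite[4.15]{Zheng} holds in each
degree separately.
\end{remq}

\section{Appendix: Semisimplicity of Frobenius}\label{s5}

The conjectures of the introduction are often stated together with the
semisimplicity of Frobenius. The same constructions show that this part also
passes between the two settings, one prime $l$ at a time.

\begin{prop}
Fix $l\neq p$. The following conditions are equivalent.
\begin{itemize}
\item[\textup{(i)}] For every smooth projective variety $Y$ over a finite field of
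characteristic $p$, Frobenius acts semisimply on $H^*_l(Y)$.
\item[\textup{(ii)}] For every variety $X$ over a local field $K$, the elements of
$W_K$ of positive degree act semisimply on $H^*_l(X)$ and on $H^*_{c,l}(X)$.
\item[\textup{(iii)}] For every smooth affine hypersurface $T$ of degree $\le3$ over
$\Q$, the elements of $W_{\Q_p}$ of positive degree act semisimply on $H^*_l(T)$.
\end{itemize}
\end{prop}

\begin{proof}
Assume (i). For $M\in\DM(\kappa)$, the spectral sequence \eqref{eq.wss} gives a
filtration of $H^i_l(M)$ whose graded pieces are semisimple and have distinct
weights. So $\Fr$ is semisimple on $H^i_l(M)$. Now (ii) follows from the
surjection in \eqref{eq.HS}, whose construction did not use (A$'$). Clearly (ii)
implies (iii).

Assume (iii). Let $Y$ be a connected smooth projective variety over $\Fpb$, and
let $n\ge1$. It suffices to show that the Frobenius of some finite field of
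definition acts semisimply on $H^n_l(Y)$. Apply the construction
\ref{ss.constr}, and descend it to the local ring at $p$ of a field $F=F_a$. With
Tate twists restored, the maps of \S~\ref{s3} are equivariant for the
decomposition group of $F$ at~$p$.

Since $U$ is affine of dimension $n$, we have $H^{n+1}(U)=H^n_l(U)_I(-1)$. The
middle arrow of \eqref{eq.gysin} is surjective. So the image of
$\partial_1:H^{n+1}(U)\to H^n(U_1^\circ)(-1)$ contains the image of
$H^n(U_1)(-1)$. By \ref{l.two}~(ii), it contains a copy of $H^n_l(Y)(-1)$. Thus
$H^n_l(Y)$ is a subquotient of $H^n_l(U)$. By \ref{l.cubic}, $H^n_l(U)$ is a
direct summand, over $F$, of a Tate twist of some $H^i_l(T)$. Now (i) follows
from (iii).
\end{proof}

\end{document}
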